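\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\W}{\mathcal W}
\newcommand{\SA}{\operatorname{SA}}
\newcommand{\EA}{\operatorname{EA}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Fibrations by planes which are not locally trivial]
{Fibrations by affine planes in characteristic zero which are not locally trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14R25, 14R10. Secondary 13B25, 16S32, 19B14.}

\keywords{Affine fibrations, Dolgachev--Weisfeiler problem, cancellation,
stable tameness, Weyl algebra, lifting of automorphisms.}

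\maketitle

\noindent{\bf Abstract.} Over any field of characteristic zero we construct an
$\A^2$-fibration over a factorial surface which is not locally trivial. This
answers the Dolgachev--Weisfeiler problem for planes over a normal base in the
negative. We also construct, over a seminormal surface, an $\A^2$-fibration which
is stably trivial but not locally trivial.

\section{\bf Introduction and main results}

\noindent Let $B$ be a commutative Noetherian ring and let $B^{[n]}$ denote a
polynomial algebra in $n$ variables over $B$. A finitely generated flat $B$-algebra
$A$ is an {\it $\A^n$-fibration} if $A\otimes_B\kappa(\p)\cong\kappa(\p)^{[n]}$ for
every prime $\p$ of $B$, where $\kappa(\p)$ is the residue field. It is {\it trivial}
if $A\cong B^{[n]}$, {\it locally trivial} if $A_\p\cong B_\p^{[n]}$ for all $\p$,
and {\it stably trivial} if $A^{[m]}\cong B^{[n+m]}$ for some $m$.

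\medskip

\noindent Throughout, $k$ is a field of characteristic zero.

\medskip

\noindent The problem of Dolgachev and Weisfeiler \cite{DW} asks whether every
$\A^n$-fibration over a normal base is locally trivial. It is also often stated
for regular bases only.

\medskip

\noindent The answer is yes for $n=1$ \cite{KW}. For $n=2$ it is no in positive
characteristic \cite{A}. For $n=3$ it is no over $\mathbb C$, even when the base is
a line, by a recent example of OpenAI \cite{O}. For $n=2$ in characteristic zero,
Sathaye \cite{Sat} proved triviality over a discrete valuation ring. Asanuma and
Bhatwadekar \cite{AB} proved it over a one-dimensional domain when the module of
differentials is free, so in particular for stably trivial fibrations. Hochster's
stably trivial example \cite{H} is nontrivial, but it is a vector bundle. The
fibrations of Bhatwadekar--Dutta and V\'en\'ereau (see \cite{BD, BP}) are stably
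trivial and have been studied as possible counterexamples.

To our knowledge, two questions on $\A^2$-fibrations in characteristic zero have
stayed open. Must they be locally trivial if the base is normal? Must they be
locally trivial if they are stably trivial? We answer both.

\begin{theorem}\label{normal}
Over the factorial domain $B=k[x,y,t]/(y^2-x^7-t^9)$ there is an $\A^2$-fibration
which is not locally trivial. It stays nontrivial over the completion of $B$ at the
origin, and over every \'etale neighbourhood of the origin.
\end{theorem}

\noindent The same construction works over many other normal surfaces.

\begin{theorem}\label{cones}
The local ring at the vertex of the cone over any smooth plane curve of degree at
least $7$ over $k$ carries a nontrivial $\A^2$-fibration.
\end{theorem}

\noindent The second question is the cancellation problem for polynomial algebras
in two variables over a local ring containing $\Q$.

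\begin{theorem}\label{cancel}
Let $R=k[y,h,q]/(q^2-h^2(h+y^5))$, a seminormal domain, and let $\m=(y,h,q)$. There
is an $\A^2$-fibration $D$ over $R$ such that
$$D^{[3]}\cong R^{[5]}\qquad\text{and}\qquad D_\m\not\cong R_\m^{[2]}.$$
\end{theorem}

\noindent The first construction contains a commutator like the one by which Belov-Kanel and Yu \cite{BY},
following Smith \cite{S}, proved stable tameness for the automorphisms of
$F\langle x,y,z\rangle$ that fix $z$. Once a variable is added, an automorphism can
be written with commutators of elementary ones. Such a product
lifts along every surjection of coefficient rings, while the original automorphism
need not lift. This happens for an automorphism of a line in Theorem \ref{normal},
and in Theorem \ref{cancel} an automorphism of a plane is lifted, after adding
variables, by a direct substitution.

\medskip

\noindent Our bases are singular. We do not decide the case $n=2$ over a regular
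base, which contains V\'en\'ereau's problem.

\section{\bf Proofs}

\noindent The three theorems will be deduced from two statements. The first is a
criterion on the base.

\begin{theorem}\label{criterion}
Let $B\supset\Q$ be a normal Noetherian local domain, and let $a\ne0$ be a nonunit
such that $\bar B=B/aB$ is reduced. Let $s$ be an element of the total ring of
fractions $\kappa$ of $\bar B$ with $s^2,s^3\in\bar B$. Suppose that
$s\cdot\overline{\partial a}\notin\bar B$ for some derivation $\partial$ of $B$.
Then the algebra $A(B,a,s)$ defined in \eqref{defA} below is a nontrivial
$\A^2$-fibration over $B$.
\end{theorem}

\noindent The second concerns lifting. Put
$$P=k[x,y],\qquad h=x^2-y^5,\qquad C=P/hP=k[s^2,s^5],$$
where $y\mapsto s^2$ and $x\mapsto s^5$. Let $P_0$ and $C_0$ be the local rings of
$P$ and $C$ at the origin. Automorphisms are algebra automorphisms over the
coefficient ring $K$. We write $J\phi$ for the Jacobian matrix of
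$(\phi(v),\phi(w))$, and $\SA_2(K)$ for the group of automorphisms $\phi$ of
$K[v,w]$ with $\det J\phi=1$.

\begin{theorem}\label{lifting}
There is $\gamma\in\SA_2(C)$ with the following properties.

{\rm i)} Its extension to $C[v,w,z_1,z_2,z_3]$ fixing the $z_i$ lifts to an
automorphism over $P$.

{\rm ii)} It does not lift to an automorphism of $P_0[v,w]$.
\end{theorem}

\noindent We begin with Theorem \ref{criterion}. In $\Z[s][v,w]$ set
$$w_1=w-sv^2,\qquad \zeta=v+w_1,\qquad f=w_1+s\zeta^2 .$$
Then $(\zeta,f)$ is a coordinate system, and $(\zeta-f,f)$ is a commutator of two
elementary automorphisms of the kind used in \cite{S,BY}. On the line $f=0$ we have
$v=\zeta+s\zeta^2$. This substitution is invertible modulo $s^2$ but not over
$\Z[s]$; the variable $w$ has been added in order to lift it. With $\ell=2v+w$,
$$f=(1+s\ell)w-2s^2v^2(v+w)+s^3v^4 .$$
Therefore $f_1=(1-s\ell)f$ and $f_2=s^2f$ have coefficients in $\Z[s^2,s^3]$.

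Now let $B$ be any Noetherian domain, let $a\ne0$ be such that $\bar B=B/aB$ is
reduced, and let $s\in\kappa$ satisfy $s^2,s^3\in\bar B$. Lift
$f_1,f_2\in\bar B[v,w]$ to $g_1,g_2\in B[v,w]$ and define
\begin{equation}\label{defA}
A=A(B,a,s)=B[v,w,\,g_1/a,\,g_2/a]\subset B[1/a][v,w].
\end{equation}
This does not depend on the lifts, and it commutes with flat base change.

\begin{lemma}\label{fibration}
The algebra $A$ is an $\A^2$-fibration over $B$, and $a^{-1}dv\wedge dw$ generates
$\bigwedge^2\Omega_{A/B}$. For every prime $\p\ni a$ the fibre has the form
$\kappa(\p)[\zeta,u]$, and $v=\zeta+s\zeta^2$ on it. Here $s$ is read as $s^3/s^2$
if $s^2\ne0$ in $\kappa(\p)$, and as $0$ otherwise.
\end{lemma}

\begin{proof}
Lift $s^2$ to $c\in B$. The elements $\theta_1=1-c\ell^2$ and $\theta_2=c$ generate
the unit ideal of $B[v,w]$. The identities
$$(1-s^2\ell^2)f_2=(s^2+s^3\ell)f_1,\qquad s^4f_1=(s^2-s^3\ell)f_2$$
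show that $A[1/\theta_i]=B[v,w,1/\theta_i][g_i/a]$. Put
$$H_i=B[v,w,1/\theta_i][u]/(g_i-au).$$
Over a prime $\p\ni a$, and where $\theta_i\ne0$, the polynomial $g_i$ is a unit
times the coordinate $f$. So $H_i$ is smooth over $B$ of relative dimension $2$, by
the Jacobian criterion. In particular it has no $a$-torsion, and hence
$H_i=A[1/\theta_i]$. The form $a^{-1}dv\wedge dw$ is, up to sign, the usual
generator of the top forms on this smooth hypersurface.

Over a prime not containing $a$ the fibre is $\kappa(\p)[v,w]$. Over a prime
$\p\ni a$, one of the $\theta_i$ becomes a nonzero constant. So the whole fibre lies
in one chart and equals $\kappa(\p)[v,w,u]/(f)=\kappa(\p)[\zeta,u]$.
\end{proof}

\noindent The obstruction to triviality is the following integrality statement.

\begin{lemma}\label{residue}
Let $B\supset\Q$ be a normal Noetherian domain with a derivation $\partial$, and
let $a\ne0$ be such that $\bar B=B/aB$ is reduced. Let $\alpha,\beta\in B[z]$
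satisfy $\alpha(0)=1$ and $a\in(\alpha,\beta)$. Suppose that
$(\bar\alpha,\bar\beta)\kappa[z]=\sigma\kappa[z]$ with $\sigma(0)=1$. Then
$\sigma'(0)\cdot\overline{\partial a}\in\bar B$.
\end{lemma}

\begin{proof}
Let $K$ be the fraction field of $B$. Over a splitting field $L$ write
$\alpha=\prod_i(1-\rho_iz)$ with $\rho_i\ne0$. The $\rho_i$ are integral over $B$.
Write $a=\mu\alpha+\lambda\beta$ with $\mu,\lambda\in B[z]$, and put
$r_i=1/\rho_i$ and $\beta_i=\beta(r_i)$. Then $a=\lambda(r_i)\beta_i$, so
$\beta_i\ne0$. The derivation $\partial$ extends uniquely to $L$, so
$$\Xi=\sum_i\rho_i\,\frac{\partial\beta_i}{\beta_i}$$
is Galois invariant and lies in $K$. We show that $a\Xi$ lies in $B$ and reduces to
$-\sigma'(0)\overline{\partial a}$.

Let $\p$ be a prime of height one and $\pi$ a uniformizer of $B_\p$. Extend the
valuation to a valuation $\nu$ of $L$ with $\nu(\pi)=1$. Let $e$ be its ramification
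index and $O$ its completed valuation ring. The residue characteristic is zero, so
$O=O'[\varpi]$, where $O'$ is unramified over the completion of $B_\p$ and
$\varpi^e=\pi u_0$ for a unit $u_0$ of $O'$. The derivation preserves $O'$, and
$\nu(\partial\varpi)\ge 1/e-1$. Hence $\nu(\partial u)>-1$ for all $u\in O$. For
$\xi\in L^*$, apply this to the unit $\xi^e\pi^{-e\nu(\xi)}$. We get
$$\nu\Big(\frac{\partial\xi}{\xi}-\nu(\xi)\frac{\partial\pi}{\pi}\Big)>-1 .$$
In particular the terms of $\Xi$ with $\nu(\rho_i)>0$ have value greater than $-1$,
and
\begin{equation}\label{polar}
\nu\Big(\Xi-\frac{\partial\pi}{\pi}\sum_{\nu(\rho_i)=0}\nu(\beta_i)\rho_i\Big)>-1 .
\end{equation}

Suppose $a\notin\p$. If $\nu(\rho_i)=0$, then $\beta_i$ and $\lambda(r_i)$ lie in
$O$ and their product is a unit, so $\nu(\beta_i)=0$. Thus $\nu(\Xi)>-1$. Since
$\nu$ takes integer values on $K$, we obtain $\Xi\in B_\p$.

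Suppose $a\in\p$. As $\bar B$ is reduced, we may take $\pi=a$. By \eqref{polar},
$a\Xi$ lies in $B_\p$ and has residue
$\overline{\partial a}\,\sum_{\nu(\rho_i)=0}\nu(\beta_i)\bar\rho_i$. Fix a root
$r=r_i$ with $\nu(r)=0$. The $O$-module $M=O[[z-r]]/(\alpha)$ is free of finite
rank. Multiplication by $\beta$ on it has determinant $\prod\beta_j$, taken over all
$j$ with $\bar\rho_j=\bar\rho_i$. So $M/\beta M$ has length $e\sum\nu(\beta_j)$,
with the same range of $j$. On the other hand $a\in(\alpha,\beta)$, so
$$M/\beta M=(O/aO)[[z-r]]/(\sigma).$$
This module has length $e$ times the multiplicity of $\bar r$ as a root of $\sigma$
over $\kappa(\p)$. That multiplicity is therefore $\sum\nu(\beta_j)$. Every root of
$\sigma$ is a root of $\bar\alpha$, and $-\sigma'(0)$ is the sum of the inverses of
the roots of $\sigma$. It follows that
$\sum_{\nu(\rho_i)=0}\nu(\beta_i)\bar\rho_i=-\sigma'(0)$.

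Since $B$ is normal, $a\Xi\in B$. Its image in
$\kappa=\prod\kappa(\p)$, the product over the primes of height one containing $a$,
is $-\sigma'(0)\overline{\partial a}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{criterion}.}
The hypothesis gives $s\notin\bar B$, so $s^2$ is not a unit of $\bar B$. Hence $s$
lies in the Jacobson radical of the finite $\bar B$-algebra $\bar B[s]$. Note also
that $s^2\bar B[s]\subset\bar B$.

Assume that $A=B[z_1,z_2]$, and write $dv=\alpha\,dz_1+\beta\,dz_2$. By Lemma
\ref{fibration}, the Jacobian determinant of $(v,w)$ is $a$ times a unit, so
$a\in(\alpha,\beta)$. On the closed fibre $v=\zeta$ is a coordinate. After
interchanging $z_1$ and $z_2$ if necessary, $\alpha_0=\alpha(0,0)$ is therefore a
unit of $B$.

In $A\otimes_B\kappa=\kappa[z_1,z_2]$ we have
$\zeta=\bar v+\bar w-s\bar v^2\in\bar B[s][z_1,z_2]$. By Lemma \ref{fibration},
$dv=(1+2s\zeta)\,d\zeta$ there, and $d\zeta$ vanishes nowhere. Hence
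$$(\bar\alpha,\bar\beta)\,\kappa[z_1,z_2]=(1+2s\zeta)\,\kappa[z_1,z_2].$$
The element $\varepsilon=1+2s\zeta(0,0)$ is a unit of $\bar B[s]$. Apply Lemma
\ref{residue} to $\alpha(z,0)/\alpha_0$ and $\beta(z,0)$, with
$\sigma=(1+2s\zeta(z,0))/\varepsilon$. Since
$\bar\alpha_0=\varepsilon\,\zeta_{z_1}(0,0)$, we have
$$\sigma'(0)=2s\bar\alpha_0\,\varepsilon^{-2}\in 2s\bar\alpha_0+s^2\bar B[s]
\subset 2s\bar\alpha_0+\bar B .$$
The lemma gives $2\bar\alpha_0\,s\,\overline{\partial a}\in\bar B$, contrary to the
hypothesis.\qed

\medskip

\noindent We turn to Theorem \ref{lifting}, where the obstruction comes from the
Weyl algebra
$$\W(K)=K\langle\hat v,\hat w\rangle/([\hat w,\hat v]-1).$$
A {\it shear} is an automorphism $(v,w+Q(v))$ or $(v+Q(w),w)$ of $K[v,w]$. Let
$\EA_2(K)$ be the group generated by the shears. The same formulas define
automorphisms of $\W(K)$. If $K$ is a field of characteristic zero, then
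$\SA_2(K)=\EA_2(K)$ by Jung's theorem, and this assignment extends to a group
homomorphism
$$\SA_2(K)\to\operatorname{Aut}\W(K),\qquad\phi\mapsto\hat\phi$$
(see \cite{D} and \cite[Section 1.1 and Theorem 1]{BK}).

\begin{lemma}\label{integral}
Let $O\supset\Q$ be a discrete valuation ring, and let $\phi\in\SA_2(O)$ have
reduction $\psi$ over the residue field. Then $\hat\phi$ is an automorphism of
$\W(O)$, and its reduction is $\hat\psi$.
\end{lemma}

\begin{proof}
Over a ring of prime characteristic $p$, put
$g^{(p)}=\sum c_{ij}^p\hat v^{pi}\hat w^{pj}$ for $g=\sum c_{ij}v^iw^j$. The map
$g\mapsto g^{(p)}$ is a ring homomorphism into the centre of the Weyl algebra. If
$\deg Q<p-1$, then $(\hat w+Q(\hat v))^p=\hat w^p+Q(\hat v)^p$; see
\cite[Section 7]{BK}. Consequently
\begin{equation}\label{frob}
\hat\eta(g^{(p)})=\eta(g)^{(p)}
\end{equation}
for every product $\eta$ of shears of degree less than $p-1$, where $\hat\eta$ is
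the corresponding product in the Weyl algebra.

Let $\pi$ be a uniformizer. Factor $\phi$ into shears over $O[1/\pi]$, and $\psi$
into shears over $O/\pi O$. Write $\hat\phi(\hat v)=\pi^{-m}\xi$, where
$\xi\in\W(O)$ has a unit coefficient. Choose a finitely generated subring
$T\subset O$ containing $\pi$, and let $\bar T$ be its image in $O/\pi O$. We may
assume that:
$\phi^{\pm1}$ and $\xi$ are defined over $T$; a coefficient of $\xi$ is a unit of
$T$; and the two factorizations are defined over $T[1/\pi]$ and $\bar T$.
For all large primes $p$ the ring $T/\pi T$ has no $p$-torsion, so $\pi$ is not a
zero divisor in $T/pT$. By \eqref{frob},
$$\xi^p=\pi^{mp}\,\phi(v)^{(p)}\quad\text{in }\W(T[1/\pi]/(p)).$$
If $m>0$, this identity holds in $\W(T/pT)$. Map it to $\W(F)$, where $F$ is a
residue field of $\bar T$ of large characteristic. We get $\xi^p=0$ and $\xi\ne0$,
which is impossible because $\W(F)$ is a domain. So $m\le0$. The same argument
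applies to $\hat w$ and to $\phi^{-1}$. Thus $\hat\phi$ is an automorphism of
$\W(O)$, and after enlarging $T$ it is one of $\W(T)$.

Let $\chi$ be the composite of the reduction of $\hat\phi$ with $\hat\psi^{-1}$.
Over each $F$ as above, \eqref{frob} gives $\chi(\hat v)^p=\hat v^p$. Comparing
terms of highest degree, we get $\chi(\hat v)=\hat v+c$, and then $c^p=0$. So $\chi$
fixes $\hat v$ over $F$, and likewise $\hat w$. The maximal ideals of $\bar T$ of
large residue characteristic have zero intersection, so $\chi=1$.
\end{proof}

\noindent Thus $\phi\mapsto\hat\phi$ preserves integrality. It does not preserve
congruences, as the next lemma shows.

\begin{lemma}\label{anomaly}
There are $\gamma_1,\gamma_2\in\EA_2(k[s])$, both congruent to the identity modulo
$s^8$, such that their commutator $\gamma$ satisfies
$$\hat\gamma(\hat v)\equiv(1-36s^3)\,\hat v\pmod{s^4}.$$
\end{lemma}

\begin{proof}
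Use the Poisson bracket with $\{w,v\}=1$. Let $g=\psi(w)$ with $\psi\in\SA_2(k)$,
and put $\hat g=\hat\psi(\hat w)$. For $c\in k$ and $j\ge1$, the automorphism
$\exp(cs^j\{g^d,\cdot\})$ is a shear conjugated by $\psi$. So it lies in
$\EA_2(k[s])$, and its image in the Weyl algebra is $\exp(cs^j\ad\hat g^{\,d})$.

Every $H\in k[v,w]$ is a linear combination of powers of linear forms. The
symmetrization map $\Sym\colon k[v,w]\to\W(k)$ is linear and sends a power of a
linear form to the same power in $\W(k)$. Multiplying the corresponding
exponentials, we obtain $e_j(H)\in\EA_2(k[s])$ with
$$e_j(H)\equiv1+s^j\{H,\cdot\},\qquad
\widehat{e_j(H)}\equiv1+s^j\ad\Sym(H)\pmod{s^{j+1}}.$$

For $Q=Q(\hat v)$ we have
\begin{align*}
(\hat w+Q)^3&=\hat w^3+3Q\hat w^2+3(Q'+Q^2)\hat w+Q''+3QQ'+Q^3,\\
\Sym(Qw^2)&=Q\hat w^2+Q'\hat w+\tfrac14Q'',\qquad
\Sym(Q^2w)=Q^2\hat w+QQ'.
\end{align*}
Hence $(\hat w+Q)^3-\Sym((w+Q)^3)=\frac14Q''$. Take $g=w+v^4$ and
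$\phi=\exp(s^j\{g^3,\cdot\})\,e_j(-g^3)$. Then
$$\phi\equiv1,\qquad\hat\phi\equiv1+s^j\ad(3\hat v^2)\pmod{s^{j+1}}.$$
Suppose that $\phi\equiv1$ modulo $s^i$, where $i>j$. Since $\det J\phi=1$, we have
$\phi\equiv1+s^i\{H,\cdot\}$ modulo $s^{i+1}$ for some $H$. Replacing $\phi$ by
$\phi\,e_i(-H)$ makes $\phi\equiv1$ modulo $s^{i+1}$, and it does not change
$\hat\phi$ modulo $s^{j+1}$. So we can arrange that $\phi\equiv1$ modulo $s^8$.

Let $\gamma_1$ be this element for $j=1$. Let $\gamma_2$ be the element for $j=2$,
conjugated by $(w,-v)$. Then
$$\hat\gamma_1\equiv1+s\ad(3\hat v^2)\pmod{s^2},\qquad
\hat\gamma_2\equiv1+s^2\ad(3\hat w^2)\pmod{s^3}.$$
For $\gamma=\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}$ we obtain
$\hat\gamma\equiv1+9s^3\ad[\hat v^2,\hat w^2]$ modulo $s^4$. Finally,
$[\hat v^2,\hat w^2]=-4\hat v\hat w-2$ and $[\hat v\hat w,\hat v]=\hat v$.
\end{proof}

\noindent Since $s^4k[s]\subset C$, both $\gamma$ and $\gamma^{-1}$ are defined
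over $C$. We took a commutator in order to make the Jacobian matrix elementary.

\begin{lemma}\label{jacobian}
The matrix $J\gamma\oplus1$ is a product of elementary $3\times3$ matrices over
$C[v,w]$.
\end{lemma}

\begin{proof}
For an ideal $I$ of a commutative ring $\Lambda$, let $E_3(I)$ be the group
generated by the elementary matrices with off-diagonal entry in $I$. Let
$E_3(\Lambda,I)$ be its normal closure in $E_3(\Lambda)$. We use two known facts
\cite{T,V}. First, $E_3(\Lambda,I^2)\subset E_3(I)$. Second, the commutator of an
element of $E_3(\Lambda)$ with an invertible matrix congruent to $1$ modulo $I$ lies
in $E_3(\Lambda,I)$.

Take $\Lambda=k[s][v,w]$ and $I=s^4\Lambda\subset C[v,w]$. Let $N$ be the group of
all $\phi\in\EA_2(k[s])$ congruent to the identity modulo $s^8$. By the chain rule
$J(\phi\psi)=\phi(J\psi)\,J\phi$, the Jacobian matrix of a product of shears lies in
$E_2(\Lambda)$. An element of $N$ changes each elementary matrix by an element of
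$E_3(I^2)$, so it acts trivially on $E_3(\Lambda)/E_3(\Lambda,I^2)$. Hence
$\phi\mapsto J\phi\oplus1$ is an antihomomorphism from $N$ to this quotient. Its
image is central, by the second fact. As $\gamma$ is a commutator in $N$, we get
$J\gamma\oplus1\in E_3(\Lambda,I^2)\subset E_3(I)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{lifting}.}
Take $\gamma$ from Lemma \ref{anomaly}.

i) Write $X=(v,w)$ and $Z=(z_1,z_2)$. Choose $F,G\in P[v,w]^2$ lifting $\gamma(X)$
and $\gamma^{-1}(X)$. Then $G(F(X))\equiv X\equiv F(G(X))$ modulo $h$. Put
$$X'=F(X)+hZ,\qquad Z'=h^{-1}\big(G(X')-X\big).$$
These are polynomials over $P$. The inverse substitution is
$$X=G(X')-hZ',\qquad Z=h^{-1}\big(X'-F(X)\big),$$
and it is polynomial in $X',Z'$ over $P$ for the same reason. So $(X',Z')$ is a
coordinate system of $P[X,Z]$. Modulo $h$, Taylor's formula gives
$$X'\equiv\gamma(X),\qquad Z'\equiv(J\gamma)^{-1}Z+H$$
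for some $H\in C[X]^2$. The map $P[X']\to C[X]$ is onto. So $H$ lifts to
$H'\in P[X']^2$, and by Lemma \ref{jacobian}, $J\gamma\oplus1$ lifts to
$M\in E_3(P[X'])$. Put $Z''=M\,(Z'-H',z_3)$, with vectors read as columns. Then
$(X',Z'')$ is a coordinate system of $P[v,w,z_1,z_2,z_3]$ which reduces to
$(\gamma(X),z_1,z_2,z_3)$.

ii) Suppose that $\gamma$ lifts to an automorphism $\Gamma$ of $P_0[v,w]$. Its
Jacobian determinant is a unit of $P_0$ congruent to $1$ modulo $h$. Dividing
$\Gamma(v)$ by it, we may assume that $\Gamma\in\SA_2(P_0)$. Apply Lemma
\ref{integral} at every prime of height one of the normal ring $P_0$. It shows that
$\hat\Gamma(\hat v)$ has coefficients in $P_0$. At the prime $hP_0$ it also shows
that $\hat\Gamma(\hat v)$ reduces to $\hat\gamma(\hat v)$. So $\hat\gamma(\hat v)$
has coefficients in $C_0\subset k[[s^2,s^5]]$. No element of this ring has a nonzero
term in $s^3$, which contradicts Lemma \ref{anomaly}.\qed

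\medskip

\noindent{\bf Proof of Theorem \ref{normal}.}
The ring $B$ is factorial because $2,7,9$ are pairwise coprime \cite{Sam}. Take
$a=t-x$, so that $\bar B=k[x,y]/(y^2-x^7-x^9)$, and take $s=y/x^2$. Then
$$s^2=x^3+x^5,\qquad s^3=y(x+x^3).$$
By Lemma \ref{fibration}, $A(B,a,s)$ is an $\A^2$-fibration over $B$.

The completion $\hat B$ at the origin is normal, since it is a two-dimensional
hypersurface with an isolated singularity. The ring $\hat B/a\hat B$ is reduced. The
derivation
$$\partial=18x\,\partial_x+63y\,\partial_y+14t\,\partial_t$$
acts on $\hat B$, and $\overline{\partial a}=-4x$. So
$s\,\overline{\partial a}=-4y/x$. This does not lie in $\hat B/a\hat B$, because
$y\ne0$ in $\hat B/(a,x)=k[y]/(y^2)$. By Theorem \ref{criterion}, the fibration is
nontrivial over $\hat B$, and hence over the local ring at the origin. The
completion of an \'etale neighbourhood at a point above the origin is the same ring
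$\hat B$ formed over a finite extension of $k$. So that case is covered too.\qed

\medskip

\noindent{\bf Proof of Theorem \ref{cones}.}
Let $F(x,y,t)$ be the equation of the curve, of degree $d\ge7$. After a general
linear change of coordinates, $F(x,y,0)$ is squarefree and monic of degree $d$ in
$y$. The local ring $B$ at the vertex is normal. Put $a=t-x^2$. The ring $\bar B$ is
reduced, since its tangent cone $k[x,y]/(F(x,y,0))$ is. Its maximal ideal
$\mathfrak n$ satisfies $y^d\in x\mathfrak n^{d-1}$, so
$\mathfrak n^{d-1+j}=x^j\mathfrak n^{d-1}$ for all $j\ge0$. Thus
$s=y^{d-1}/x^3$ has
$$s^2\in x^{d-7}\bar B,\qquad s^3\in x^{2d-11}\bar B .$$
The Euler derivation gives $\overline{\partial a}=-x^2$, and so
$s\,\overline{\partial a}=-y^{d-1}/x$. This is not in $\bar B$, because
$\bar B/x\bar B=k[y]/(y^d)$. Theorem \ref{criterion} applies.\qed

\medskip

\noindent{\bf Proof of Theorem \ref{cancel}.}
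Setting $q=xh$ identifies $R$ with the subring $k[y]+hP$ of $P$. If an element $b$
of the fraction field has $b^2,b^3\in R$, then $b\in P$, and the image of $b$ in $C$
has its square and cube in $k[y]$. So $b\in R$, and $R$ is seminormal. With $\gamma$
as in Theorem \ref{lifting}, define
$$D=\{\,g\in P[v,w]\ :\ (g\bmod h)\in k[y][\gamma(v),\gamma(w)]\,\}.$$
Let $(X',Z'')$ be the coordinate system found in the proof of Theorem
\ref{lifting} i). Both $D[z_1,z_2,z_3]$ and $R[X',Z'']$ are the full preimage of
$k[y][\gamma(X),z_1,z_2,z_3]$ under reduction modulo $h$. Therefore
\begin{equation}\label{stable}
D[z_1,z_2,z_3]=R[X',Z'']\cong R^{[5]}.
\end{equation}

So $D$ is a retract of $R^{[5]}$, and hence is finitely generated and flat. Put
$\mathfrak c=hP$. Multiplying \eqref{stable} by $P$ or by $\mathfrak c$ and setting
$z_i=0$, we get $PD=P[v,w]$ and $\mathfrak cD=hP[v,w]$. Thus
$$D/\mathfrak cD=k[y][\gamma(v),\gamma(w)],\qquad D[1/h]=R[1/h][v,w].$$
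We have $R/\mathfrak c=k[y]$, and a prime of $R$ containing $h$ contains
$\mathfrak c$. Hence $D$ is an $\A^2$-fibration.

Assume that $D_\m=R_\m[U]$ for a pair $U=(U_1,U_2)$. The origin is the only prime of
$P$ above $\m$, so $P\otimes_RR_\m=P_0$. From $PD=P[v,w]$ we see that $U$ is a
coordinate system of $P_0[v,w]$. Modulo $h$, both $U$ and $\gamma(X)$ are coordinate
systems of the same polynomial algebra over $k[y]_{(y)}$. So
$\gamma(X)\equiv\Theta(U)$ for an invertible polynomial map $\Theta$ over
$k[y]_{(y)}$. This ring is contained in $P_0$, so $\Theta(U)$ is a coordinate system
of $P_0[v,w]$ lifting $\gamma(X)$. This contradicts Theorem \ref{lifting} ii).\qed

\begin{remark}
The algebra \eqref{defA} is also defined over regular bases, for instance with
$B=k[x,y]$, $a=x^2-y^3$ and $s=x/y$. There $s\,\overline{\partial a}\in\bar B$ for
every $k$-derivation $\partial$, so Theorem \ref{criterion} says nothing. We do not
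know whether this fibration is trivial.
\end{remark}

\section{\bf Acknowledgements}

\noindent Besides \cite{S,BY}, we have drawn on the following work. Modifying a
trivial fibration along a curve in a special fibre is Asanuma's method \cite{A}. The
ideal $(f_1,f_2)$ is a copy of Schanuel's invertible module, and the curve it defines
is a nontrivial $\A^1$-fibration over the cusp of the known type \cite{Y}. The
commutator formula modulo a square-zero ideal, and substitutions of the form $X+hZ$,
appear in \cite[Section 3]{BEW}. The correction by shears, one order at a time, is
that of \cite{EMV}. Lemma \ref{residue} is an elementary counterpart of the use of
differential forms to detect $NK_0$, as in \cite{Sr,CHWW}. The passage to the centre
in large characteristic in Lemma \ref{integral}, including the final injectivity
argument, is taken from \cite{BK}.

\end{document}
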